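\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\nn}{\|\cdot\|}
\newcommand{\nc}{|\cdot|}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Asplund averaging without loss]{Asplund averaging without loss in the moduli of convexity and smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Pisier, a Banach space of martingale type $p$ and martingale cotype $q$ has an equivalent $p$-uniformly smooth norm and an equivalent $q$-uniformly convex norm. Whether a single norm can have both properties has been an open problem, as the known averaging procedures degrade the exponents. We give a positive answer, which extends to arbitrary moduli. Every norm has an $\eps$-perturbation whose modulus of smoothness is larger by a factor of at most $1+\eps$, and which has, up to constants, the modulus of convexity of any prescribed equivalent norm. The new norm is an envelope, and the proof develops the principle that convexification preserves semi-concavity.
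\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Renorming, Asplund averaging, uniform convexity, uniform smoothness, martingale type and cotype, convex envelope.

\noindent\textbf{2020 Mathematics Subject Classification:} 46B03, 46B20, 46B09, 52A41.

\section{Introduction}

Pisier's renorming theorem \cite{pisier75} links the geometry of a real Banach space $X$ to the behaviour of its martingales. The geometry of an equivalent norm $N$ is measured by its moduli of convexity and smoothness,
\begin{align*}
\delta_N(t)&:=\inf\big\{1-N(x)\ :\ N(x\pm k)\le 1,\ \ N(2k)\ge t\big\}, && 0<t\le 2,\\
\rho_N(\tau)&:=\sup\Big\{\frac{N(x+h)+N(x-h)}{2}-1\ :\ N(x)=1,\ \ N(h)\le\tau\Big\}, && \tau\ge0.
\end{align*}
Let $1<p\le 2\le q<\infty$. The norm $N$ is \emph{$p$-uniformly smooth} if $\rho_N(\tau)\le K\tau^p$, and \emph{$q$-uniformly convex} if $\delta_N(t)\ge t^q/K$, for some constant $K$. The space $(X,\nn_0)$ has \emph{martingale type $p$} with constant $T$, respectively \emph{martingale cotype $q$} with constant $C$, if
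\[
\E\|M_n\|_0^p\le T^p\sum_{i=0}^n\E\|M_i-M_{i-1}\|_0^p,\qquad\text{resp.}\qquad
\sum_{i=0}^n\E\|M_i-M_{i-1}\|_0^q\le C^q\,\E\|M_n\|_0^q,
\]
for all $X$-valued martingales $M_0,\dots,M_n$, where $M_{-1}=0$. The theorem says that martingale type $p$ is equivalent to the existence of a $p$-uniformly smooth renorming, and martingale cotype $q$ to that of a $q$-uniformly convex one. It also says that every superreflexive space has both properties for some $p$ and $q$, which sharpens a result of Enflo \cite{enflo}.

The two renormings come from separate constructions. This raises the following question, see \cite[Chapter 10]{pisier16}, and \cite[Chapter IV]{DGZ}, \cite{GMZ} for the surrounding problems.
\begin{quote}
\emph{If $X$ has an equivalent $p$-uniformly smooth norm and an equivalent $q$-uniformly convex norm, does it have an equivalent norm with both properties?}
\end{quote}

Without the exponents, the answer is classical. Asplund's averaging \cite{asplund} merges a uniformly smooth and a uniformly convex norm into one that is both. Shorter arguments, by a series of norms or by Baire category, were found in \cite{JZ,FZZ}. These methods do not retain the moduli, and neither does complex interpolation between the two norms (cf.\ \cite{CR}). The latter yields the exponents $1/p_\theta=(1-\theta)/p+\theta$ and $q_\theta=q/\theta$, so that one of them approaches its original value only when the other degenerates. A positive answer is known for Banach lattices that are $p$-convex and $q$-concave, where the lattice operations can be used \cite{figiel}, \cite[1.d.8, 1.f.1]{LT}. We are not aware of an earlier answer for general spaces.

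\medskip
We show that no loss is necessary, whatever the moduli are. In fact, the modulus of smoothness can be kept almost exactly.

\begin{theorem}\label{main}
There is an absolute constant $c\in(0,1)$ with the following property. Let $\nn$ and $\nc$ be norms on $X$ such that $|x|\le\|x\|\le D|x|$ for all $x$. Denote by $\rho$ the modulus of smoothness of $\nn$, and by $\delta$ the modulus of convexity of $\nc$. Then, for every $\eps\in(0,1]$, there is a norm $N$ on $X$ such that:
\begin{enumerate}
\item[(i)] $(1-\eps)\|x\|\le N(x)\le\|x\|$ for all $x\in X$;
\item[(ii)] $\rho_N(\tau)\le(1+\eps)\,\rho(\tau)$ for all $\tau\ge0$;
\item[(iii)] $\delta_N(t)\ge c\,\eps\,\delta(c\,t/D)$ for all $t\in(0,2]$;
\item[(iv)] every isometry of $\nn$ is an isometry of $N$.
\end{enumerate}
\end{theorem}

The dependence on $\eps$ and $D$ in (iii) is of optimal order, even if (ii) is not required; see Section \ref{cube}. For moduli of power type, Theorem \ref{main} answers the question above. The constants do not depend on the space, so the next statement has content in finite dimensions too.

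\begin{corollary}\label{power}
Assume that $(X,\nn_0)$ has martingale type $p$ with constant $T$ and martingale cotype $q$ with constant $C$. Then there is a norm $N$ with $\frac12\nn_0\le N\le\nn_0$ and
\[
\rho_N(\tau)\le 3\,(T\tau)^p,\qquad \delta_N(t)\ge\Big(\frac{c'\,t}{C}\Big)^{q},
\]
where $c'>0$ is an absolute constant. In particular, a Banach space has an equivalent norm that is both $p$-uniformly smooth and $q$-uniformly convex if and only if it has martingale type $p$ and martingale cotype $q$.
\end{corollary}

Since Theorem \ref{main} is not restricted to power types, countably many norms can be merged at once. The resulting norms are moreover dense among all equivalent norms.

\begin{theorem}\label{dense}
Let $\nn_0,\nn_1,\nn_2,\dots$ be equivalent norms on $X$, and let $\delta_j,\rho_j$ be the moduli of $\nn_j$. For every $\eps\in(0,1]$ there are a norm $N$ and constants $K_j\ge1$ such that:
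\begin{enumerate}
\item[(i)] $(1-\eps)\nn_0\le N\le\nn_0$, and every isometry of $\nn_0$ is an isometry of $N$;
\item[(ii)] $\rho_N(\tau)\le K_j\,\rho_j(\tau)$ and $\delta_N(t)\ge K_j^{-1}\delta_j(t/K_j)$ for all $j\ge1$, $\tau\ge 0$, $t\in(0,2]$.
\end{enumerate}
\end{theorem}

The idea of the proof comes from optimal transport. Bo{\l}botowski and Bouchitt\'e \cite{BB} establish a Kantorovich--Rubinstein duality under the two-sided constraint $-\Id\le\nabla^2u\le\Id$. Their decisive step \cite[Lemma 3.5]{BB} obtains both bounds from one-sided ones: the convex envelope $v$ of a semi-concave function $f$ is still semi-concave. One can see this as follows. If $\frac12\big(f(\cdot+h)+f(\cdot-h)\big)\le f+\omega$ for a number $\omega$, then
\[
\tfrac12\big(v(\cdot+h)+v(\cdot-h)\big)-\omega
\]
is a convex minorant of $f$, and so it lies below $v$. All that matters here is that convexity is stable under suprema, averages and translations. This suggests taking for $N$ the largest minorant of the smooth norm that has the required amount of uniform convexity.

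Translations are badly suited to this task. They destroy homogeneity, and globally uniformly convex functions of at most quadratic growth exist only on spaces with a $2$-uniformly convex renorming \cite{BGHV}. We use instead the linear maps $\Id\pm R$, where $R$ has rank one. They distort the convexity inequalities, but only by an amount controlled by the modulus of smoothness. The defect is then repaired by mixing in a comparable amount of a uniformly convex norm. This is done in Proposition \ref{envelope}, which is the new ingredient.

Several related ideas are due to others. The smoothing effect of convexification predates \cite{BB}; it appears in \cite{cepedello,KK,ALM}. Pisier's norms are themselves envelopes. Averaging over a pair of automorphisms, in place of two translations, is a device of Bedford and Taylor \cite{BT} for the complex Monge--Amp\`ere equation. Lemmas \ref{upper} and \ref{lower} are variants of the estimates by which Figiel and Pisier \cite{FP,figiel} computed the moduli of $L_r(X)$.

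\medskip
Section \ref{prelim} recalls the classical facts that we use and converts the moduli into bounds on second differences. The three results above are proved in Section \ref{proofs}. Section \ref{examples} contains examples. Section \ref{nearest} gives an application to nearest point maps and lists two remaining questions.

\subsection*{Notations}
\begin{itemize}
\item $X$ is a real Banach space of dimension at least two, and all norms on $X$ are equivalent to the given one. An isometry is a surjective linear isometry.
\item Multiplying a norm by a positive constant does not change its moduli. We use this without comment.
\item For $u:X\to\R$, the second difference of $u$ is
\[
\Delta_h u(x):=\tfrac12\big(u(x+h)+u(x-h)\big)-u(x).
\]
It is non-negative when $u$ is convex. We write $\Delta_hN^r$ for $\Delta_h(N^r)$.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Classical facts on the moduli}
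For any norm $N$, the function $\delta_N$ is non-decreasing, while $\rho_N$ is convex, non-decreasing and satisfies $\rho_N(\tau)\le\tau$. Hilbert spaces have the best possible moduli \cite{nordlander,lindenstrauss}, which gives
\begin{equation}\label{hilbert}
\delta_N(t)\le 1-\sqrt{1-t^2/4}\le \frac{t^2}{4},\qquad
\rho_N(\tau)\ge\sqrt{1+\tau^2}-1\ge\frac13\min\{\tau,\tau^2\}.
\end{equation}
By a result of Figiel \cite{figiel} (see also \cite[Section 1.e]{LT}), there is an absolute constant $L\ge1$ such that
\begin{equation}\label{fig}
\frac{\delta_N(s)}{s^2}\le L\,\frac{\delta_N(t)}{t^2}\quad(0<s\le t\le2),\qquad
\frac{\rho_N(t)}{t^2}\le L\,\frac{\rho_N(s)}{s^2}\quad(0<s\le t).
\end{equation}
The letter $L$ is reserved for this constant. For Corollary \ref{power} only, we need the quantitative form of Pisier's theorem \cite{pisier75}, \cite[Chapter 10]{pisier16}.

\begin{theorem}[Pisier]\label{pis}
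If $(X,\nn_0)$ has martingale type $p$ with constant $T$, then there is a norm $N_1$ such that
\[
\nn_0\le N_1\le T\nn_0,\qquad \Delta_hN_1^p(x)\le T^p\|h\|_0^p\quad\forall\,x,h\in X.
\]
If it has martingale cotype $q$ with constant $C$, then there is a norm $N_2$ such that
\[
C^{-1}\nn_0\le N_2\le\nn_0,\qquad \Delta_kN_2^q(x)\ge C^{-q}\|k\|_0^q\quad\forall\,x,k\in X.
\]
\end{theorem}

\subsection{Second differences of powers of a norm}
We will work with $r$-th powers of norms, where $r>1$ is close to $1$. The corresponding measure of smoothness is
\begin{equation}\label{sigma}
\sigma_{N,r}(\tau):=\sup\bigg\{\Big(\frac{N(x+h)^r+N(x-h)^r}{2}\Big)^{1/r}\ :\ N(x)=1,\ \ N(h)\le\tau\bigg\}\ \ge\ 1 .
\end{equation}

\begin{lemma}\label{upper}
Let $N$ be a norm and $1<r\le2$.
\begin{enumerate}
\item[(i)] For all $\tau\ge0$ we have $\sigma_{N,r}(\tau)-1\le\big(1+3(r-1)\big)\rho_N(\tau)$.
\item[(ii)] If $N(x)\le1$, then $\Delta_hN^2(x)\le 3L\,\rho_N(N(h))+4N(h)^2$ for all $h\in X$.
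\end{enumerate}
\end{lemma}

\begin{proof}
Write the two numbers $N(x+h)$, $N(x-h)$, in some order, as $m\pm d$ with $d\ge0$. Then $m\ge N(x)$ and $d\le\min\{m,N(h)\}$.

(i) Let $N(x)=1$ and $N(h)\le\tau$. By H\"older's inequality, the $r$-mean of $m\pm d$ is at most $m^{1-\theta}(m^2+d^2)^{\theta/2}$, where $\theta=2(1-1/r)$. This quantity equals
\[
m\Big(1+\frac{d^2}{m^2}\Big)^{1-1/r}\le m+(r-1)\frac{d^2}{m}\le 1+\rho_N(\tau)+(r-1)\min\{\tau,\tau^2\},
\]
and we conclude by \eqref{hilbert}.

(ii) If $N(x)\le N(h)$, then $\Delta_hN^2(x)\le4N(h)^2$. Otherwise $m\le2N(x)$, and
\[
\Delta_hN^2(x)=\big(m+N(x)\big)\big(m-N(x)\big)+d^2\le 3N(x)^2\rho_N\Big(\frac{N(h)}{N(x)}\Big)+N(h)^2 .
\]
As $N(x)\le1$, the first term is at most $3L\rho_N(N(h))$ by \eqref{fig}.
\end{proof}

Next we express uniform convexity by inequalities that are \emph{linear} in $N(k)^r$ and $N(x)^r$. Such inequalities can be averaged, and this is what allows us to treat arbitrary moduli.

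\begin{lemma}\label{lower}
Let $N$ be a norm, $1<r\le2$, and $\psi(t):=\min\{(r-1)t^2,\delta_N(t)\}$. (By \eqref{hilbert}, $\psi=\delta_N$ when $r=2$.)
\begin{enumerate}
\item[(i)] If $k\neq0$ and $a:=\max\{N(x+k),N(x-k)\}$, then
\[
\Delta_kN^r(x)\ge\tfrac18\,a^r\,\psi\big(N(k)/a\big).
\]
\item[(ii)] For all $x,k\in X$ and $t\in(0,\frac12]$,
\[
\Delta_kN^r(x)\ge\frac{\psi(t)}{8L}\Big(\frac{N(k)^r}{(2t)^r}-N(x)^r\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By symmetry and homogeneity, we may assume that $a=N(x+k)=1$. Put $b:=N(x-k)\le1$, $s:=N(k)\le1$ and $m:=(1+b)/2\ge N(x)$. Then
\[
\Delta_kN^r(x)=\Big(\frac{1+b^r}{2}-m^r\Big)+\Big(m^r-N(x)^r\Big),
\]
and both terms are non-negative.

Suppose that $1-b\ge s$. The function $\xi\mapsto\xi^r-\frac{r-1}{2}\xi^2$ is convex on $[0,1]$. Hence the first term is at least $\frac{r-1}{2}\big(\frac{1-b}{2}\big)^2\ge\frac18(r-1)s^2$.

Suppose now that $1-b<s$. The vectors $y:=b(x+k)$ and $z:=x-k$ both have norm $b$, and
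\[
y-z=2k-(1-b)(x+k),\qquad x=\frac{y+z}{2}+\frac{1-b}{2}(x+k).
\]
The first identity gives $N(y-z)>s$. It follows that $2b>s>1-b$, so $b>\frac13$. It also follows that $N\big(\frac{y+z}{2}\big)\le b\,(1-\delta_N(s))$, because $b\le 1$. The second identity now gives $N(x)\le m-b\,\delta_N(s)$. Since $m^{r-1}\ge\frac12$, the second term is at least $m^{r-1}(m-N(x))\ge\frac16\delta_N(s)$.

(ii) If $N(k)\le2tN(x)$, the right-hand side is non-positive. Otherwise $a\le N(x)+N(k)\le N(k)/t$, so $s:=N(k)/a$ lies in $[t,1]$. By \eqref{fig} we have $\psi(s)/s^2\ge\psi(t)/(Lt^2)$. Therefore
\[
a^r\psi(s)=N(k)^r\,s^{2-r}\,\frac{\psi(s)}{s^2}\ge\frac{\psi(t)}{L}\,\frac{N(k)^r}{t^r},
\]
and the claim follows from (i).
\end{proof}

\begin{lemma}\label{sum}
Let $N$ and $G$ be norms with $N\le G\le DN$. If $G^2-\eta N^2$ is convex for some $\eta>0$, then
\[
\delta_G(t)\ge\frac{\eta}{8L}\,\delta_N\Big(\frac{t}{8D}\Big)\qquad\forall\,t\in(0,2].
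\]
\end{lemma}

\begin{proof}
Let $G(x\pm k)\le1$ and $G(2k)\ge t$, and put $t':=t/(8D)\le\frac14$. Then $N(x)\le1$ and $N(k)\ge4t'$. By Lemma \ref{lower}(ii) with $r=2$,
\[
2\big(1-G(x)\big)\ge1-G(x)^2\ge\Delta_kG^2(x)\ge\eta\,\Delta_kN^2(x)\ge\frac{3\eta}{8L}\,\delta_N(t').\qedhere
\]
\end{proof}

\section{Proofs}\label{proofs}

\subsection{The uniformly convex envelope of a norm}
Fix a norm $\nn$, an exponent $r\in(1,2]$, and a set $\Lambda\subset[0,\infty)^2$. Let $\sigma:=\sigma_{\nn,r}$ be as in \eqref{sigma}. We denote by $\CC$ the class of all seminorms $M\le\nn$ such that
\begin{equation}\label{class}
\Delta_kM^r(x)\ge a\|k\|^r-b\|x\|^r\qquad\forall\,x,k\in X,\ \ \forall\,(a,b)\in\Lambda.
\end{equation}
If one member of $\CC$ satisfies these inequalities with room to spare, then the largest member inherits the smoothness of $\nn$.

\begin{proposition}\label{envelope}
Assume that there is a norm $G\le\nn$ such that
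\begin{equation}\label{spare}
\Delta_kG^r(x)\ge 2a\|k\|^r-b\|x\|^r\qquad\forall\,x,k\in X,\ \ \forall\,(a,b)\in\Lambda.
\end{equation}
Then the envelope $N(x):=\sup\{M(x):M\in\CC\}$ has the following properties:
\begin{enumerate}
\item[(i)] $N$ is a norm, $N\in\CC$, and $G\le N\le\nn$;
\item[(ii)] every isometry of $\nn$ is an isometry of $N$;
\item[(iii)] if $x\neq0$ and $\|h\|\le\tau\|x\|$, then
\begin{equation}\label{key}
\Delta_hN^r(x)\le\big(\sigma(\tau)^r-1\big)\big(2N(x)^r-G(x)^r\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $G\in\CC$, the envelope is a seminorm between $G$ and $\nn$, hence a norm. For $M\in\CC$ and $(a,b)\in\Lambda$, inequality \eqref{class} gives
\[
M(x)^r+a\|k\|^r-b\|x\|^r\le\tfrac12\big(N(x+k)^r+N(x-k)^r\big).
\]
Taking the supremum over $M$, we find that $N\in\CC$.

(ii) If $U$ is an isometry of $\nn$, then $M\mapsto M\circ U$ is a bijection of $\CC$. Thus $N\circ U=N$.

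(iii) By the Hahn--Banach theorem there is $\ell\in X^*$ with $\ell(x)=1$ and $\|\ell\|=1/\|x\|$. The operator $Ry:=\ell(y)\,h$ satisfies $Rx=h$ and $\|Ry\|\le\tau\|y\|$. Put $s:=\sigma(\tau)^r-1\ge0$. By convexity and by the definition of $\sigma$,
\begin{equation}\label{twosided}
\|y\|^r\le\tfrac12\big(\|y+Ry\|^r+\|y-Ry\|^r\big)\le(1+s)\|y\|^r\qquad\forall\,y\in X .
\end{equation}
Define a competitor $M\ge0$ by
\[
(1+2s)\,M(y)^r:=\tfrac12\big(N(y+Ry)^r+N(y-Ry)^r\big)+s\,G(y)^r .
\]
We claim that $M\in\CC$. It is a seminorm, being an $\ell_r$-sum of three seminorms. The bound $M\le\nn$ follows from $N,G\le\nn$ and the right inequality in \eqref{twosided}.

To check \eqref{class}, fix $y,k\in X$ and $(a,b)\in\Lambda$. As $R$ is linear,
\[
(1+2s)\,\Delta_kM^r(y)=\tfrac12\sum_{\pm}\Delta_{k\pm Rk}N^r(y\pm Ry)+s\,\Delta_kG^r(y).
\]
We apply \eqref{class} to $N$, and then \eqref{twosided}, using its left inequality for $k$ and its right inequality for $y$. This gives
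\[
\tfrac12\sum_{\pm}\Delta_{k\pm Rk}N^r(y\pm Ry)\ge\tfrac12\sum_\pm\big(a\|k\pm Rk\|^r-b\|y\pm Ry\|^r\big)\ge a\|k\|^r-(1+s)\,b\|y\|^r .
\]
Adding $s$ times \eqref{spare}, we obtain
\[
(1+2s)\,\Delta_kM^r(y)\ge(1+2s)\big(a\|k\|^r-b\|y\|^r\big),
\]
and the claim is proved.

By the definition of $N$, we conclude that $M(x)\le N(x)$. Since $Rx=h$, this reads
\[
\tfrac12\big(N(x+h)^r+N(x-h)^r\big)\le(1+2s)N(x)^r-s\,G(x)^r ,
\]
which is \eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Set
\[
\eta:=\frac{\eps}{24L}\le\frac1{24},\qquad r:=1+\eta,\qquad G(x)^2:=(1-\eta)\|x\|^2+\eta\,|x|^2 .
\]

\smallskip\noindent\textbf{Step 1: construction of $N$.}
The norm $G$ satisfies $\nc\le G\le\nn\le D\nc$, as well as
\begin{equation}\label{close}
G\ge(1-\eta)\nn,\qquad G^r\ge(1-\eta)\nn^r .
\end{equation}
By Lemma \ref{sum} and \eqref{hilbert},
\begin{equation}\label{psi}
\psi(t):=\min\{\eta t^2,\delta_G(t)\}\ge\frac{\eta}{8L}\,\delta\Big(\frac{t}{8D}\Big).
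\end{equation}
We take $\Lambda:=\{(a_t,b_t):0<t\le\frac12\}$, where
\[
b_t:=\frac{\psi(t)}{8L},\qquad a_t:=\frac{b_t}{(8t)^r}.
\]
By \eqref{close} we have $G(k)^r/(2t)^r\ge2\|k\|^r/(8t)^r$, while $G(x)\le\|x\|$. Hence Lemma \ref{lower}(ii), applied to $G$, gives \eqref{spare}. Let $N$ be the envelope from Proposition \ref{envelope}. Assertions (i) and (iv) of the theorem follow from \eqref{close} and parts (i), (ii) of the proposition.

\smallskip\noindent\textbf{Step 2: the modulus of convexity.}
Let $t\in(0,2]$, $N(x\pm k)\le1$ and $N(2k)\ge t$. Put $t':=t/48$. Then $\|k\|\ge t/2=3\cdot8t'$, and $\|x\|^r\le N(x)^r/(1-\eta)\le2$ by \eqref{close}. Since $N\in\CC$,
\[
2\big(1-N(x)\big)\ge1-N(x)^r\ge\Delta_kN^r(x)\ge b_{t'}\,(3^r-2)\ge b_{t'} .
\]
In view of \eqref{psi}, we get
\[
\delta_N(t)\ge\frac{\eta}{128L^2}\,\delta\Big(\frac{t}{384D}\Big).
\]
This proves (iii) with $c:=1/(3072L^3)$.

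\smallskip\noindent\textbf{Step 3: the modulus of smoothness.}
Let $N(x)=1$ and $N(h)\le\tau$. Then $\|x\|\ge1$, and by \eqref{close},
\[
\|h\|\le\tau':=(1+2\eta)\tau,\qquad 2N(x)^r-G(x)^r\le1+\eta .
\]
Writing $\sigma$ for $\sigma(\tau')$, we deduce from \eqref{key} that
\[
\tfrac12\big(N(x+h)^r+N(x-h)^r\big)\le1+(1+\eta)(\sigma^r-1)\le\big(1+(1+\eta)(\sigma-1)\big)^r .
\]
For the last inequality, note that the convex function $\lambda\mapsto(1+\lambda(\sigma-1))^r$ agrees with the affine function $\lambda\mapsto1+\lambda(\sigma^r-1)$ at $\lambda=0$ and $\lambda=1$. It therefore dominates it for $\lambda\ge1$. The arithmetic mean does not exceed the $r$-mean, so Lemma \ref{upper}(i) yields
\[
\rho_N(\tau)\le(1+\eta)(\sigma-1)\le(1+\eta)(1+3\eta)\,\rho(\tau').
\]
Finally, by the convexity of $\rho$ and \eqref{fig},
\[
\rho(\tau')\le(1-2\eta)\rho(\tau)+2\eta\,\rho(2\tau)\le(1+8L\eta)\,\rho(\tau).
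\]
As $(1+\eta)(1+3\eta)(1+8L\eta)\le e^{12L\eta}=e^{\eps/2}\le1+\eps$, assertion (ii) follows.
\qed

\subsection{Proof of Corollary \ref{power}}
Let $N_1,N_2$ be the norms of Theorem \ref{pis}. We first move them close to $\nn_0$ by setting
\[
\|x\|^p:=\inf_{y\in X}\big\{\|x-y\|_0^p+N_1(y)^p\big\},\qquad |x|^q:=\tfrac12\big(\|x\|_0^q+N_2(x)^q\big).
\]
Both formulas define norms lying between $2^{-1/2}\nn_0$ and $\nn_0$. If $y$ is almost optimal for $x$, we may use $y\pm h$ for $x\pm h$. This gives the first of the following bounds, and the second is immediate:
\[
\Delta_h\nn^p(x)\le T^p\|h\|_0^p\le2\,T^p\|h\|^p,\qquad \Delta_k\nc^q(x)\ge\tfrac12\,C^{-q}|k|^q .
\]
Hence the modulus of smoothness of $\nn$ and the modulus of convexity of $\nc$ satisfy
\[
\rho(\tau)\le2\,(T\tau)^p,\qquad \delta(t)\ge\frac1{2q}\Big(\frac{t}{2C}\Big)^q\ge\Big(\frac{t}{4C}\Big)^q .
\]
We apply Theorem \ref{main} to $\nn$ and $2^{-1/2}\nc$, with $D=2$ and $\eps=\frac14$. The resulting norm satisfies $\frac12\nn_0\le N\le\nn_0$ and
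\[
\rho_N(\tau)\le\frac52\,(T\tau)^p,\qquad \delta_N(t)\ge\frac c4\Big(\frac{c\,t}{8C}\Big)^q\ge\Big(\frac{c^2\,t}{32\,C}\Big)^q .
\]
The ``only if'' part of the last assertion is contained in Pisier's characterization \cite{pisier75}.
\qed

\subsection{Proof of Theorem \ref{dense}}
After rescaling, we may assume that $\nn_0\le\nn_j\le D_j\nn_0$ for $j\ge1$. We collect all the convexity in one norm and all the smoothness in another, and then merge the two. Below, $K_j\ge1$ denotes a constant that may change from line to line but does not depend on $t$ or $\tau$.

\smallskip\noindent\textbf{Step 1: the convex norm.}
Let $|x|^2:=\sum_{j\ge1}2^{-j}D_j^{-2}\|x\|_j^2$. This is an equivalent norm. Lemma \ref{sum}, applied with $G=\nc$ and with a suitable multiple of $\nn_j$ in the role of $N$, gives
\begin{equation}\label{allconvex}
\delta_{\nc}(t)\ge K_j^{-1}\delta_j(t/K_j)\qquad\forall\,j\ge1 .
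\end{equation}

\smallskip\noindent\textbf{Step 2: the smooth norm.}
Let $\lambda:=2/\eps\ge2$, and define the seminorm
\[
S(x)^2:=\inf\Big\{\|x_0\|_0^2+\lambda^2\sum_{j\ge1}2^j\|x_j\|_j^2\ :\ x=\sum_{j\ge0}x_j\Big\},
\]
where only finitely many $x_j$ are non-zero. Clearly $S\le\nn_0$. By the Cauchy--Schwarz inequality, $\|x\|_0\le(1+\lambda^{-2})^{1/2}S(x)$, so $S\ge(1-\frac\eps2)\nn_0$.

Fix $j\ge1$, and let $S(x)=1$ and $S(h)\le\tau\le1$. Then $\|h\|_j\le2D_j\tau$. An almost optimal decomposition of $x$ has $\|x_j\|_j\le1$, and replacing $x_j$ by $x_j\pm h$ gives decompositions of $x\pm h$. By Lemma \ref{upper}(ii), \eqref{fig} and \eqref{hilbert},
\[
\Delta_hS^2(x)\le\lambda^22^j\big(3L\,\rho_j(2D_j\tau)+16D_j^2\tau^2\big)\le K_j\,\rho_j(\tau).
\]
Since $\Delta_hS(x)\le\frac12\Delta_hS^2(x)$ when $S(x)=1$, we get $\rho_S(\tau)\le K_j\rho_j(\tau)$ for $\tau\le1$. For $\tau\ge1$ we have $\rho_S(\tau)\le\tau\le3\rho_j(\tau)$ by \eqref{hilbert}.

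\smallskip\noindent\textbf{Step 3: symmetrization.}
Let $\mathcal U$ be the isometry group of $\nn_0$, and put
\[
\|x\|:=\inf\Big\{\sum_{i=1}^nS(U_ix_i)\ :\ n\ge1,\ \ x=\sum_{i=1}^nx_i,\ \ U_i\in\mathcal U\Big\}.
\]
This is a $\mathcal U$-invariant norm between $(1-\frac\eps2)\nn_0$ and $\nn_0$. Let $\|x\|=1$ and $\|h\|\le\tau$, so that $S(Uh)\le2\tau$ for all $U\in\mathcal U$. Given a decomposition of $x$ with non-zero terms, set $s_i:=S(U_ix_i)$ and $s:=\sum_is_i\ge1$. From $x\pm h=\sum_i\big(x_i\pm\frac{s_i}{s}h\big)$ we obtain
\[
\tfrac12\big(\|x+h\|+\|x-h\|\big)\le\sum_is_i\big(1+\rho_S(2\tau)\big)=s\,\big(1+\rho_S(2\tau)\big).
\]
As $s$ can be taken arbitrarily close to $1$, it follows that
\begin{equation}\label{allsmooth}
\rho_{\nn}(\tau)\le\rho_S(2\tau)\le4L\,\rho_S(\tau)\le K_j\,\rho_j(\tau)\qquad\forall\,j\ge1 .
\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.}
Apply Theorem \ref{main} to $\nn$ and a suitable multiple of $\nc$, with $\eps/2$ in place of $\eps$. Assertion (i) holds because $(1-\frac\eps2)^2\ge1-\eps$ and $\nn$ is $\mathcal U$-invariant. Assertion (ii) follows from \eqref{allconvex} and \eqref{allsmooth}.
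\qed

\section{Examples}\label{examples}

\subsection{The cube}\label{cube}
Let $X=\R^n$ with $n\ge2$. Take for $\nn$ the $\ell_\infty$ norm, and for $\nc$ the Euclidean norm divided by $\sqrt n$. Then $D=\sqrt n$ and $\delta(t)\ge t^2/8$, so Theorem \ref{main}(iii) gives
\[
\delta_N(1)\ge\frac{c^3}{8}\cdot\frac{\eps}{n}.
\]
Conversely, let $\eps\le\frac12$ and let $N$ be any norm with $(1-\eps)\nn\le N\le\nn$. Put $x_1:=e_1$, and let $x_{i+1}$ be the one of $x_i\pm e_{i+1}$ on which $N$ is larger. Then $N(x_{i+1})\le1\le N(2e_{i+1})$, and so $N(x_i)\le(1-\delta_N(1))\,N(x_{i+1})$. Iterating, we get $1-\eps\le(1-\delta_N(1))^{n-1}$, whence
\[
\delta_N(1)\le\frac{-\log(1-\eps)}{n-1}\le4\,\frac{\eps}{n}.
\]
Thus, in Theorem \ref{main}(iii), neither $\eps$ nor $D$ can be replaced by its power with exponent less than $1$.

\subsection{All exponents at once}
Let $X$ be superreflexive. Let $p_X$ be the supremum of its martingale types and $q_X$ the infimum of its martingale cotypes; these need not be attained. Choose martingale types $p_j\to p_X$ and martingale cotypes $q_j\to q_X$, taking constant sequences when the limits are attained. Apply Theorem \ref{dense} to the corresponding norms of Pisier. We obtain a \emph{single} norm that is $p$-uniformly smooth for every martingale type $p$ of $X$, and $q$-uniformly convex for every martingale cotype $q$ of $X$. Such norms are dense among the equivalent norms.

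\subsection{Bounded groups of operators}
Let $\Gamma$ be a bounded group of invertible operators on a superreflexive space $(X,\nn)$. It is known that $\Gamma$ preserves some norm that is both uniformly convex and uniformly smooth \cite[Proposition 2.3]{BFGM}. Taking $\|x\|_0:=\sup_{U\in\Gamma}\|Ux\|$ in Theorem \ref{dense}, we see that the norm of the previous example can be chosen $\Gamma$-invariant. In particular, complex spaces receive complex norms, and an unconditional basis can be made $1$-unconditional.

\section{Nearest point maps}\label{nearest}

\subsection{H\"older retractions onto convex sets}
Some estimates require both moduli of the same norm. A typical one is Bj\"ornest{\aa}l's bound for the metric projection \cite{bjornestal}, see also \cite[Chapter 2]{BL}. By Corollary \ref{power}, its exponent is now determined by the isomorphic invariants of the space. For completeness we include a proof.

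\begin{theorem}\label{holder}
Let $N$ be the norm of Corollary \ref{power}, let $F\subset X$ be non-empty, closed and convex, and let $P:X\to F$ be the nearest point map for $N$. Then
\[
N(Px-Py)\le K\,N(x-y)^{p/q}\qquad\text{whenever } N(x-Px)\le1,\ \ N(x-y)\le1,
\]
where $K$ depends only on $p,q,T,C$.
\end{theorem}

\begin{proof}
The map $P$ is well defined because $N$ is uniformly convex. Put $h:=y-x$, and define $z,k$ by
\[
z-k=x-Px,\qquad z+k=y-Py .
\]
Then $N(z\pm k)\le2$ and $Py-Px=h-2k$. The midpoint $m$ of $Px$ and $Py$ belongs to $F$, and it satisfies $x-m=z-h/2$ and $y-m=z+h/2$. By the minimality of $Px$ and $Py$,
\[
\Delta_kN^2(z)\le\Delta_{h/2}N^2(z)=4\,\Delta_{h/4}N^2(z/2).
\]
Lemma \ref{lower}(i) with $r=2$ bounds the left-hand side from below by $2^{-1-q}(c'N(k)/C)^q$. Lemma \ref{upper}(ii) bounds the right-hand side from above by $(36LT^p+1)N(h)^p$. Hence $N(k)$ is at most a constant times $N(h)^{p/q}$, and so is $N(h-2k)$.
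\end{proof}

\subsection{Open problems}
Our construction spends a small amount of smoothness in order to gain convexity. We do not know whether this is necessary.

\begin{prob}
Does Theorem \ref{main} remain true with $\rho_N\le\rho$ in (ii), possibly with worse constants in (iii)?
\end{prob}

The right inequality in \eqref{twosided} is used at every point of $X$, so the method needs \emph{uniform} smoothness. It says nothing about the pointwise form of the averaging problem, for which we refer to \cite{DGZ,GMZ}.

\begin{prob}
If $X$ has a Fr\'echet smooth norm and a locally uniformly convex norm, does it have a norm with both properties?
\end{prob}

\begin{thebibliography}{99}

\bibitem{asplund} E. Asplund: Averaged norms. \emph{Israel J. Math.} 5:227--233, 1967.

\bibitem{ALM} D. Azagra, E. Le Gruyer, C. Mudarra: Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\mathrm{conv}}$ extensions of 1-jets in Hilbert and superreflexive spaces. \emph{J. Funct. Anal.} 274:3003--3032, 2018.

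\bibitem{BFGM} U. Bader, A. Furman, T. Gelander, N. Monod: Property (T) and rigidity for actions on Banach spaces. \emph{Acta Math.} 198:57--105, 2007.

\bibitem{BT} E. Bedford, B.A. Taylor: The Dirichlet problem for a complex Monge--Amp\`ere equation. \emph{Invent. Math.} 37:1--44, 1976.

\bibitem{BL} Y. Benyamini, J. Lindenstrauss: \emph{Geometric Nonlinear Functional Analysis, Vol.~1}. American Mathematical Society, 2000.

\bibitem{bjornestal} B.O. Bj\"ornest{\aa}l: Local Lipschitz continuity of the metric projection operator. \emph{Banach Center Publ.} 4:43--53, 1979.

\bibitem{BB} K. Bo{\l}botowski, G. Bouchitt\'e: Kantorovich--Rubinstein duality theory for the Hessian. arXiv:2412.00516, 2024.

\bibitem{BGHV} J. Borwein, A.J. Guirao, P. H\'ajek, J. Vanderwerff: Uniformly convex functions on Banach spaces. \emph{Proc. Amer. Math. Soc.} 137:1081--1091, 2009.

\bibitem{cepedello} M. Cepedello-Boiso: On regularization in superreflexive Banach spaces by infimal convolution formulas. \emph{Studia Math.} 129:265--284, 1998.

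\bibitem{CR} M. Cwikel, S. Reisner: Interpolation of uniformly convex Banach spaces. \emph{Proc. Amer. Math. Soc.} 84:555--559, 1982.

\bibitem{DGZ} R. Deville, G. Godefroy, V. Zizler: \emph{Smoothness and Renormings in Banach Spaces}. Longman, Harlow, 1993.

\bibitem{enflo} P. Enflo: Banach spaces which can be given an equivalent uniformly convex norm. \emph{Israel J. Math.} 13:281--288, 1972.

\bibitem{FZZ} M. Fabian, L. Zaj\'{\i}\v{c}ek, V. Zizler: On residuality of the set of rotund norms on a Banach space. \emph{Math. Ann.} 258:349--351, 1982.

\bibitem{figiel} T. Figiel: On the moduli of convexity and smoothness. \emph{Studia Math.} 56:121--155, 1976.

\bibitem{FP} T. Figiel, G. Pisier: S\'eries al\'eatoires dans les espaces uniform\'ement convexes ou uniform\'ement lisses. \emph{C. R. Acad. Sci. Paris S\'er. A} 279:611--614, 1974.

\bibitem{GMZ} A.J. Guirao, V. Montesinos, V. Zizler: \emph{Open Problems in the Geometry and Analysis of Banach Spaces}. Springer, Cham, 2016.

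\bibitem{JZ} K. John, V. Zizler: A short proof of a version of Asplund's norm averaging theorem. \emph{Proc. Amer. Math. Soc.} 73:277--278, 1979.

\bibitem{KK} B. Kirchheim, J. Kristensen: Differentiability of convex envelopes. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 333:725--728, 2001.

\bibitem{lindenstrauss} J. Lindenstrauss: On the modulus of smoothness and divergent series in Banach spaces. \emph{Michigan Math. J.} 10:241--252, 1963.

\bibitem{LT} J. Lindenstrauss, L. Tzafriri: \emph{Classical Banach Spaces II: Function Spaces}. Springer, Berlin, 1979.

\bibitem{nordlander} G. Nordlander: The modulus of convexity in normed linear spaces. \emph{Ark. Mat.} 4:15--17, 1960.

\bibitem{pisier75} G. Pisier: Martingales with values in uniformly convex spaces. \emph{Israel J. Math.} 20:326--350, 1975.

\bibitem{pisier16} G. Pisier: \emph{Martingales in Banach Spaces}. Cambridge University Press, 2016.

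\end{thebibliography}

\end{document}
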